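\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill$\square$\vskip .2cm}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\P{\mathbb P}\def\E{\mathbb E}
\def\L{\mathcal L}\def\D{\mathcal D}\def\W{\mathcal W}\def\m{\mathfrak m}
\def\s{\mathsf s}\def\a{\mathsf a}\def\r{\varrho}\def\e{\mathbf e}
\def\dv{\operatorname{div}}
\def\la{\langle\!\langle}\def\ra{\rangle\!\rangle}

\begin{document}
\title{Invariance principle for a tagged particle in $d\geq 2$ asymmetric simple exclusion out of equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Non-equilibrium fluctuations of a tagged particle in simple exclusion have been studied for symmetric jump rates, and in one dimension with nearest-neighbor jumps. With a drift in $d\geq2$, an invariance principle has been available only in equilibrium and for $d\geq3$.

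We start the process from a smooth density profile and follow a typical particle up to the first shock. Its displacement from the hydrodynamic flow line converges, in diffusive scale, to a Gaussian process solving a linear stochastic equation. This is proved for every finite-range jump rate with a drift in $d\geq3$, and in $d=2$ when the antisymmetric part of the rate is supported on a line. For the other rates in $d=2$, the component transversal to the drift converges. The main tools are forward-backward martingales out of equilibrium, a comparison of two tagged particles, and a multiscale transport estimate.
\end{abstract}

\noindent{\sl AMS subject classifications}: Primary 60K35; secondary 60F17, 82C22.

\section{Introduction and Results}

Since Spitzer \cite{Spitzer}, one has wanted to show that a single particle in an exclusion process moves on large scales as a diffusion whose coefficients are set by the surrounding density. In equilibrium much of this is known. There is a law of large numbers \cite{Saada}. There are Gaussian limits for mean-zero rates \cite{KV}, \cite{V}, for nearest-neighbor rates with a drift in $d=1$ \cite{K}, and for rates with a drift in $d\geq3$ \cite{SVY}. In the remaining cases with a drift, Sethuraman \cite{S} bounded the variance by $Ct$. See \cite{KLO}, and section 10.5 of \cite{Notes}, for reviews.

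Out of equilibrium, the particle must be followed through an evolving profile. For symmetric rates, Rezakhanlou \cite{R-pr} found the limit for a particle picked at random, and Jara and Landim \cite{JL} treated the nearest-neighbor case in $d=1$. With a drift, there are the hydrodynamic limit \cite{R-hyd}, a law of large numbers for tagged particles \cite{R-lln}, and fluctuation results for height functions in $d=1$ \cite{R-clt}. We know of no non-equilibrium central limit theorem for the tagged particle with a drift in $d\geq2$. The goal of this article is to prove one (Theorems \ref{main} and \ref{planar}).

There are two difficulties. The particle travels a distance of order $N$ and fluctuates on order $\sqrt N$, so the density along its path is needed to precision $o(N^{-1/2})$. The relative entropy method just misses this. Also, in $d=2$ the drift of the particle has infinite $H_{-1}$ norm for the symmetrized dynamics. As in \cite{S}, we make use of the fact that the particle outruns density fluctuations.

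We now define the model. Let $d\geq2$, and let $p$ be a finite-range jump rate on $\Z^d$ with $p(0)=0$. Its symmetric and antisymmetric parts are $\s$ and $\a$. We assume that $\s$ is irreducible and that $m=\sum_z zp(z)\neq0$. The exclusion process $\eta(t)$ on the torus $(\Z/N\Z)^d$ has generator
$$LF(\eta)=\sum_{y,z}p(z)\eta_y(1-\eta_{y+z})\big(F(\eta^{y,y+z})-F(\eta)\big),$$
where $\eta^{y,y'}$ is $\eta$ with the values at $y,y'$ exchanged. Let $\rho_0:(\R/\Z)^d\to(0,1)$ be smooth, and let $\mu_0$ be the product measure with densities $\rho_0(y/N)$. The hydrodynamic equation
\begin{equation}\label{burgers}
\partial_t\rho+m\cdot\nabla\big(\rho(1-\rho)\big)=0,\qquad\rho(0,\cdot)=\rho_0,
\end{equation}
has a smooth solution up to time $T_*=(2\max m\cdot\nabla\rho_0)^{-1}\in(0,\infty]$. We fix $T<T_*$. The flow line from $u$ is the solution of
$$\dot\chi^u=m\big(1-\rho(t,\chi^u)\big),\qquad\chi^u(0)=u.$$

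Choose a site $x$ with probability proportional to $\rho_0(x/N)$, start the process from $\mu_0(\cdot\,|\,\eta_x=1)$, and tag the particle at $x$. Let $\P_N$ be the resulting law and $X(t)$ the position of the particle, lifted to $\Z^d$. We study
$$Z_N(t)=\frac{X(Nt)-N\chi^{X(0)/N}(t)}{\sqrt N},\qquad0\leq t\leq T.$$
In section 3 we construct a continuous, positive definite matrix function $\sigma^2(\r)$, $0<\r<1$, which depends only on $p$. With $B$ a standard Brownian motion, let $Z^u$ solve
\begin{equation}\label{sde}
dZ^u=-m\,\big(\nabla\rho(t,\chi^u(t))\cdot Z^u\big)\,dt+\sigma\big(\rho(t,\chi^u(t))\big)\,dB,\qquad Z^u(0)=0.
\end{equation}

\begin{theorem}\label{main}
Suppose that $d\geq3$, or that $d=2$ and $\a(z)=0$ unless $z$ is parallel to $m$. Consider the conditional law of $Z_N$ given $(X(0),\eta(0))$, and the law of $Z^u$ with $u=X(0)/N$. Their bounded Lipschitz distance on $D([0,T],\R^d)$ tends to $0$ in $\P_N$-probability.
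\end{theorem}

In particular, there are exceptional sets of $o(N^d)$ sites with the following property. If $x_N$ is not exceptional and $x_N/N\to u$, then $Z_N\Rightarrow Z^u$ for the particle started at $x_N$ under $\mu_0(\cdot\,|\,\eta_{x_N}=1)$. The condition in $d=2$ covers the usual driven lattice gas, with a field along a lattice axis. For the other planar rates we have the following.

\begin{theorem}\label{planar}
Let $d=2$ and let $n$ be orthogonal to $m$. Then $n\cdot Z_N$ converges to $n\cdot Z^u$ in the sense of Theorem \ref{main}, and $\sup_{t\leq T}|Z_N(t)|/\sqrt{\log N}$ is tight. If $\rho_0$ is constant, the full conclusion of Theorem \ref{main} holds.
\end{theorem}

Constant profiles identify $\sigma^2(\r)$ as the equilibrium self-diffusion matrix, which for $d\geq3$ is that of \cite{SVY}. The drift term in (\ref{sde}) has no counterpart in equilibrium. For example, take nearest-neighbor rates with $m=\e_1$, and let $\rho_0$ depend only on $u_2$. Then $T_*=\infty$ and
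$$\operatorname{Var}Z^u_1(t)=(\sigma^2)_{11}\,t+\tfrac13\rho_0'(u_2)^2(\sigma^2)_{22}\,t^3,$$
which is the law of dispersion in a shear flow.

We mention what is left open. As in \cite{R-pr}, the theorems concern all but a vanishing fraction of the particles, and not a prescribed one. They stop at the first shock. The condition on $\a$ in $d=2$ enters only in Proposition \ref{density}. There a logarithm, connected with planar superdiffusivity \cite{Yau04}, \cite{Moulard}, prevents us from treating a non-gradient transversal current.

Several ideas in the proof are borrowed. The entropy estimate follows Yau \cite{Yau91} and Jara and Menezes \cite{JM}, and forward-backward martingales are due to Lyons and Zheng \cite{LZ}. Proposition \ref{corrector} is a form of the relaxed sector condition of \cite{HTV}. Its proof uses the sublinearity of a cocycle, as in \cite{O} and \cite{KT}, and the variance bound of \cite{S} is an essential input. In $d\geq3$ we use the fluctuation-dissipation theorem of \cite{LY}, \cite{LOV}. It was applied to corrections of (\ref{burgers}) in \cite{LOY}.

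Section 2 collects preliminaries. In section 3 the theorems are deduced from three propositions, which are proved in sections 4, 5 and 6.

\section{Preliminaries}

Constants $C,c$ may depend on $d,p,\rho_0,T$. Let $I\subset(0,1)$ be a compact interval containing the range of $\rho$. Let $P_\r$ be the Bernoulli product measure on $\Z^d$, let $Q_\r=P_\r(\cdot\,|\,\eta_0=1)$, and let $(\tau_x\eta)_y=\eta_{x+y}$. Put
$$g_N=\log N\ \ (d=2),\qquad g_N=1\ \ (d\geq3),\qquad h_N=g_N/N.$$

\subsection{Forms}
A \emph{bond} is a pair $e=\{b,b'\}$ with $\s_e=\s(b'-b)>0$. The first endpoint $b$ is chosen in a translation-invariant way. Because $d\geq2$, two sites outside a set of at most two sites can be joined by a path of bonds which avoids that set and has length at most $C$ times their distance. We use this fact freely.

A \emph{marked state} is a pair $(x,\eta)$ with $\eta_x=1$. If exactly one end of $e$ is occupied, the involution $T_e$ moves that particle to the other end, together with any mark it carries. Otherwise $T_e$ does nothing. Let $\nabla_eF=F\circ T_e-F$ and
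$$c_e=p(b'-b)\eta_b(1-\eta_{b'})+p(b-b')\eta_{b'}(1-\eta_b).$$
Then $c_e+c_e\circ T_e=2\s_e$ when $\eta_b\neq\eta_{b'}$. The operator $\sum_ec_e\nabla_e$ is $L$ on configurations. On marked states it is the generator $\L$ of $(X(t),\eta(t))$.

A \emph{form} is a family of functions $\omega=(\omega_e)$ with $\omega_e\circ T_e=-\omega_e$. Its \emph{divergence} is $\dv\omega=\sum_e\omega_e$. A function or form on marked states is \emph{covariant} if it is unchanged when mark, configuration and bond are translated together. It is then given by functions of $\zeta=\tau_x\eta$. It is \emph{local} if, in addition, it involves finitely many coordinates of $\zeta$ and finitely many bonds near the mark. For covariant forms set
$$\langle\xi,\omega\rangle_\r=\sum_eE_{Q_\r}[\xi_e(0,\zeta)\omega_e(0,\zeta)],\qquad\|\omega\|_\r^2=\langle\omega,\omega\rangle_\r.$$
For local $F$ and $\omega$, we have $E_{Q_\r}[F\dv\omega]=-\frac12\langle\nabla F,\omega\rangle_\r$ and $-E_{Q_\r}[F\L F]\geq c\|\nabla F\|_\r^2$. Hence
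\begin{equation}\label{energy}
\L F=\dv\omega\quad\Longrightarrow\quad\|\nabla F\|_\r\leq C\|\omega\|_\r.
\end{equation}

\begin{lemma}\label{isdiv}
Let $f(\zeta)$ depend on the sites in $[-R,R]^d$ and have mean zero under every $Q_{\r'}$. Then $f=\dv\omega$ for a local form with $\|\omega\|_\r\leq CR^C\|f\|_{L^2(Q_\r)}$ for all $\r$.
\end{lemma}

{\it Proof.} Let $\Lambda=[-R,R]^d\setminus\{0\}$. The function $f$ has mean zero given the number of particles in $\Lambda$. Random transpositions of $\Lambda$ at unit rates have spectral gap at least $1$ \cite{DS}. So $f=\sum_{\{y,y'\}\subset\Lambda}(F(\zeta^{y,y'})-F(\zeta))$ with $\|F\|_{L^2}\leq\|f\|_{L^2}$. Each transposition is a product of at most $CR$ maps $T_e$ with $0\notin e$. Telescoping writes each summand as a sum of terms $\nabla_eF'$, where $F'$ has the same law as $F$. \qed

\subsection{Entropy Estimates}
Let $\mu_t$ be the law of $\eta(t)$ started from $\mu_0$, and let $E$ denote expectation for this process. Since moves permute the particles, the law of $(X(t),\eta(t))$ under $\P_N$ is
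\begin{equation}\label{palm}
\eta_x\,\mu_t(\eta)\Big/\sum_y\rho_0(y/N).
\end{equation}
For $t\leq TN$, put $\rho_y=\rho_y(t)=\rho(t/N,y/N)$ and $\bar\eta_y=\eta_y-\rho_y$. Let $\nu_t$ be the product measure with densities $\rho_y(t)$. Define the relative entropy $H_t=H(\mu_t|\nu_t)$ and
$$\D_e(t)=\sum_\eta\big(\sqrt{\mu_t(T_e\eta)}-\sqrt{\mu_t(\eta)}\big)^2.$$
For a form $\omega$ on configurations, Schwarz inequality gives
\begin{equation}\label{ibp}
2|E\omega_e|\leq\sum_\eta|\omega_e|\,|\mu_t(T_e\eta)-\mu_t(\eta)|\leq2(E\omega_e^2)^{1/2}\D_e^{1/2}.
\end{equation}
For a local function $F$, write $[F]_y=F(\tau_y\eta)-E_{\nu_t}F(\tau_y\eta)$.

\begin{lemma}\label{HW}
Let $F$ be local and let $A$ be a matrix whose columns are indexed by the torus. Then $E|A[F]|^2\leq C_F(\|A\|_{HS}^2+\|A\|_{op}^2H_t)$.
\end{lemma}

{\it Proof.} Under $\nu_t$ the $[F]_y$ are bounded, centered and finitely dependent. By the inequalities of H\"older and Hoeffding, $E_{\nu_t}e^{v\cdot[F]}\leq e^{C|v|^2}$. Take $v=\sqrt{2\gamma}A^{\mathsf T}g$, with $g$ a standard Gaussian vector and $\gamma=c\|A\|_{op}^{-2}$. Averaging over $g$ gives $E_{\nu_t}e^{\gamma|A[F]|^2}\leq e^{C\gamma\|A\|^2_{HS}}$. Now apply the entropy inequality. \qed

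\begin{lemma}\label{quad}
Fix $z\neq0$ and let $1\leq w\leq C\sqrt N$. Let $\Gamma^i$ be finitely many positive functions on the torus such that $\sum_i\Gamma^i\leq C$, and $\Gamma^i(y')\leq C\Gamma^i(y)$ for $|y-y'|\leq w$. If $|k^i|\leq\Gamma^i$, then $\sum_yk^i(y)\bar\eta_y\bar\eta_{y+z}=\dv\omega^i+R^i$, where
$$\sum_{i,e}\frac{E(\omega_e^i)^2}{\Gamma^i(b)}\leq C(N^dg_N+NH_t),\qquad\sum_iE|R^i|\leq C(N^dw^{-d}+N^{d-1}g_N+H_t).$$
\end{lemma}

{\it Proof.} Let $\kappa$ be uniform on $\{1,\dots,\lceil w\rceil\}^d$. By the flow lemma of \cite{JM}, there is a nearest-neighbor flow from $\delta_{(1,\dots,1)}$ to $\kappa*\kappa$, supported in $[1,2w+2]^d$, with $\|\phi\|_1\leq Cw$ and $\|\phi\|_2^2\leq Cg_N$. Prepend a path from $z$, and replace each edge by a bounded path of bonds avoiding $0$. This gives a flow $\phi$ on bonds from $\delta_z$ to $\kappa*\kappa$ with the same bounds. Then
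$$\sum_yk^i(y)\bar\eta_y\bar\eta_{y+z}=\sum_e(\bar\eta_b-\bar\eta_{b'})h^i_e+\sum_xA^i_xB_x,$$
where
$$h_e^i=\sum_y\phi(e-y)k^i(y)\bar\eta_y,\quad A_x^i=\sum_y\kappa(x-y)k^i(y)\bar\eta_y,\quad B_x=\sum_y\kappa(y)\bar\eta_{x+y}.$$
As $h_e^i$ does not involve $\eta_b$ or $\eta_{b'}$, the functions $\omega_e^i=(\eta_b-\eta_{b'})h_e^i$ define a form. The map $\bar\eta\mapsto(h_e^i/\sqrt{\Gamma^i(b)})_{i,e}$ has squared Hilbert--Schmidt norm at most $CN^dg_N$ and squared operator norm at most $Cw^2$. So Lemma \ref{HW} gives the first bound.

The same lemma bounds $\sum_{i,x}E[(A_x^i)^2/\Gamma^i(x)+\Gamma^i(x)B_x^2]$ by $C(N^dw^{-d}+H_t)$. The rest of $R^i$ is $\sum_e(\rho_{b'}-\rho_b)h_e^i$. By Schwarz inequality it contributes at most $CN^{d/2-1}(N^dg_N+NH_t)^{1/2}\leq C(N^{d-1}g_N+H_t)$. \qed

\begin{proposition}\label{entropy}
We have $\ \sup_{t\leq TN}H_t+\int_0^{TN}\sum_e\D_e(t)\,dt\leq CN^dh_N$.
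\end{proposition}

{\it Proof.} Let $\lambda_y=\log(\rho_y/(1-\rho_y))$. The uniform measure is invariant, so $\frac d{dt}\sum\mu_t\log\mu_t\leq-\sum_e\s_e\D_e$. Therefore
$$H_t'\leq-\sum_e\s_e\D_e-E\sum_y\dot\lambda_y\bar\eta_y-E\sum_{y,z}p(z)(\lambda_{y+z}-\lambda_y)\eta_y(1-\eta_{y+z}).$$
Expand in $\bar\eta$. The constant term is a Riemann sum for $-N^{d-1}\int m\cdot\nabla\rho=0$. The linear terms cancel by (\ref{burgers}). Both statements hold up to $O(N^{d-2})$. What remains is a finite number of sums $\sum_yk(y)\bar\eta_y\bar\eta_{y+z}$ with $|k|\leq C/N$. Lemma \ref{quad} with $\Gamma\equiv1$ and $w=\sqrt N$, together with (\ref{ibp}), gives
$$H_t'+\tfrac12\sum_e\s_e\D_e\leq C(H_t/N+N^{d-2}g_N).$$
Since $H_0=0$, Gronwall's inequality finishes the proof. \qed

We record two consequences of Lemma \ref{HW} and Proposition \ref{entropy}. For a deterministic kernel $k$,
\begin{equation}\label{linear}
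N^{-d}\sum_xE\Big(\sum_yk(y)\bar\eta_{x+y}\Big)^2\leq C\big(\|k\|_2^2+\|k\|_1^2h_N\big).
\end{equation}
Taking for $A$ a single row of signs gives local equilibrium: for local $F$,
\begin{equation}\label{le}
\sup_{t\leq TN}N^{-d}\sum_x\big|EF(\tau_x\eta(t))-E_{P_{\rho_x(t)}}F\big|\to0.
\end{equation}

\subsection{Forward-Backward Bounds}

\begin{lemma}\label{fb}
Let $\omega$ be a bounded, time-dependent form and let $t\leq TN$.

(a) If $\omega$ is a form on configurations, then
$$E\Big|\int_0^t\dv\omega\,ds\Big|\leq C\Big(\int_0^t\sum_eE\omega_e^2\,ds\Big)^{1/2}+C\int_0^t\sum_e(E\omega_e^2)^{1/2}\D_e^{1/2}ds.$$

(b) If $\omega$ is a form on marked states and $\omega_e(x,\eta)=0$ unless $e\subset x+\Lambda$, then
$$\E_N\sup_{t\leq TN}\Big|\int_0^t\dv\omega\,ds\Big|\leq C(1+|\Lambda|h_N)^{1/2}\Big(\int_0^{TN}\sum_e\E_N\omega_e^2\,ds\Big)^{1/2}.$$
\end{lemma}

{\it Proof.} Read backward in time, either process applies $T_e$ at rate $(c_e\circ T_e)\,\mu_s(T_e\eta)/\mu_s(\eta)$. For the marked process this follows from (\ref{palm}). Sum the quantity $\omega_e/2\s_e$, evaluated just before the jump, over all jumps. Compensate this sum once forward and once backward in time, and subtract. Using $\omega_e\circ T_e=-\omega_e$, we get
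$$\int_0^t\dv\omega\,ds=M^*_t-M_t+\int_0^t\sum_e\frac{c_e\circ T_e}{2\s_e}\Big(1-\frac{\mu_s(T_e\eta)}{\mu_s(\eta)}\Big)\omega_e\,ds.$$
Here $M$ is a martingale and $M^*$ is the increment of a backward martingale. The second moment of each is the expected sum of its squared jumps, which is at most $C\int\sum_eE\omega_e^2\,ds$.

Part (a) follows from (\ref{ibp}). For (b), use Doob's inequality for the martingales. By (\ref{palm}) and the argument for (\ref{ibp}), the last integrand has expected absolute value at most $C(\sum_e\E_N\omega_e^2)^{1/2}(|\Lambda|N^{-d}\sum_e\D_e)^{1/2}$. Now apply Proposition \ref{entropy}. \qed

\section{Proofs of Theorems \ref{main} and \ref{planar}}

Write $y=(y_\parallel,y_\perp)$ for the components of $y$ along $m$ and in $m^\perp$. Fix smooth, even, compactly supported probability densities $\alpha$ on $\R$ and $\beta$ on $m^\perp$. Let $\alpha_\ell$ and $\beta_r$ be their dilations to scales $\ell$ and $r$. For $r\geq1$ put
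$$\ell_r=r^{d-1/2},\qquad V_r=\ell_rr^{d-1},\qquad k_r(y)=\alpha_{\ell_r}(y_\parallel)\beta_r(y_\perp).$$
For a function $f$ on $\R^d$, let $f^\square(y)$ be its average over the unit cube centered at $y$. Set $K_r=k_r^\square$ and
$$\zeta^{(r)}=\sum_{y\neq0}K_r(y)\zeta_y+K_r(0)\zeta_{\e_1}.$$
Let $r_N$ be the largest power of $2$ with $r_N^{2d-8/5}\leq N$. Then $r_N\leq N^{5/12}$ and
\begin{equation}\label{scales}
V_{r_N}\asymp Nr_N^{1/10},\qquad\ell_{r_N}\asymp\sqrt N\,r_N^{3/10}.
\end{equation}
Finally, write $\zeta(s)=\tau_{X(s)}\eta(s)$ and $\r_s=\rho_{X(s)}(s)$.

The first proposition replaces the drift of the particle by an average over a large fixed region. The second enlarges the region to scale $r_N$. The third identifies the density on that scale.

\begin{proposition}\label{corrector}
Let $f$ be local with mean zero under every $Q_{\r'}$. For each $\r\in(0,1)$ and $\epsilon>0$, there are a local function $\theta$ and a local form $\omega$ with $f=-\L\theta+\dv\omega$ and $\|\omega\|_\r<\epsilon$.
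\end{proposition}

\begin{proposition}\label{transport}
For $r\geq1$ and $\r\in I$, there are a local function $\Theta_r$ and a local form $\omega_r^\r$ such that
\begin{equation}\label{tid}
\r\,(\zeta^{(r)}-\zeta^{(2r)})=-\L\Theta_r+\dv\omega_r^\r,\qquad\|\nabla\Theta_r\|_\r+\|\omega_r^\r\|_\r\leq Cr^{-1/4}.
\end{equation}
Moreover, for $r\leq r_N$,
\begin{equation}\label{tbound}
\E_N\sup_{t\leq TN}\Big|\int_0^t\r_s\big(\zeta^{(r)}(s)-\zeta^{(2r)}(s)\big)ds\Big|\leq Cr^{-1/8}\sqrt N.
\end{equation}
\end{proposition}

\begin{proposition}\label{density}
Under the hypothesis of Theorem \ref{main},
$$\frac1{N^{d+1}}\sum_x\int_0^{TN}E\Big|\sum_yK_{r_N}(y)\bar\eta_{x+y}(t)\Big|\,dt=o(N^{-1/2}).$$
\end{proposition}

We now prove the theorems in three steps.\vskip .2cm

{\it Step 1: the matrix $\sigma^2$.} The drift of the tagged particle is $v(\zeta)=\sum_zzp(z)(1-\zeta_z)$. Let $R$ be a power of $2$, and apply Proposition \ref{corrector} to the components of $v-m(1-\zeta^{(R)})$. The identity obtained does not involve $\r$, and the norm of a local form is continuous in $\r$. So a finite smooth partition of unity $\{\varphi_j\}$ on $I$ gives $\theta_R^\r=\sum_j\varphi_j(\r)\theta_j$ and $\omega^{R,\r}=\sum_j\varphi_j(\r)\omega_j$ such that
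\begin{equation}\label{fd}
v=m(1-\zeta^{(R)})-\L\theta_R^\r+\dv\omega^{R,\r},\qquad\|\omega^{R,\r}\|_\r\leq1/R\qquad(\r\in I).
\end{equation}
With $X$ denoting the position of the mark, define
$$A_R^\r(\zeta)=\sum_ec_e\big(\nabla_e(X+\theta_R^\r)\big)^{\otimes2},\qquad\sigma_R^2(\r)=E_{Q_\r}A_R^\r.$$
For $R<R'$, (\ref{fd}) and (\ref{tid}) give
$$\L\Big(\theta^\r_R-\theta^\r_{R'}-\frac m\r\sum_r\Theta_r\Big)=\dv\Big(\omega^{R,\r}-\omega^{R',\r}-\frac m\r\sum_r\omega_r^\r\Big),$$
where the sums are over dyadic $r\in[R,R')$. By (\ref{energy}), $\|\nabla(\theta_R^\r-\theta_{R'}^\r)\|_\r\leq CR^{-1/4}$. Thus $\sigma_R^2$ converges uniformly on $I$ to a continuous limit $\sigma^2$. The same estimate shows that the limit does not depend on the choices made.

We may replace $c_e$ by $\s_e$ in the expectation defining $\sigma_R^2$. Hence $\sigma_R^2(\r)$ dominates the variational expression for the self-diffusion matrix of the symmetric process. That matrix is positive definite in $d\geq2$ \cite{KV}, \cite{Spohn}.\vskip .2cm

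{\it Step 2: martingale approximation.} Let $M^R$ be the Dynkin martingale of $X(t)+\theta_R^{\r_t}(\zeta(t))$. Its jumps are bounded by a constant $C_R$. The variation of $\r_t$ adds only $O(1/N)$ to its compensator per unit time. By (\ref{fd}),
\begin{equation}\label{decomp}
X(t)-X(0)=\int_0^tm(1-\r_s)\,ds+M_t^R+\mathcal E_t^R-mF_t,
\end{equation}
where $F_t=\int_0^t(\zeta^{(r_N)}(s)-\r_s)\,ds$ and
$$\mathcal E^R_t=\int_0^t\dv\omega^{R,\r_s}\,ds-m\int_0^t\big(\zeta^{(R)}(s)-\zeta^{(r_N)}(s)\big)ds+O(C_R).$$

In the first integral we may evaluate the weights $\varphi_j$ at $\rho_b(s)$ instead of $\r_s$, at a cost $O(C_R)$. The integrand is then the divergence of a form. By Lemma \ref{fb}(b) and (\ref{le}), the supremum of the integral has mean at most $(C/R+o(1))\sqrt N$.

For the second integral, sum (\ref{tbound}) over dyadic $r\in[R,r_N)$. The factor $\r_s$ is removed by an integration by parts, since the total variation of $1/\r_s$ on $[0,TN]$ is tight. Thus, for each $\delta>0$,
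\begin{equation}\label{err}
\lim_{R\to\infty}\limsup_{N\to\infty}\P_N\Big(\sup_{t\leq TN}|\mathcal E_t^R|>\delta\sqrt N\Big)=0.
\end{equation}

Next, $K_{r_N}$ is even. So when the mark is at $x$,
$$\zeta^{(r_N)}-\rho_x=\sum_yK_{r_N}(y)\bar\eta_{x+y}+O\big(\ell_{r_N}^2N^{-2}+V_{r_N}^{-1}\big),$$
and the error is $O(N^{-3/4})$. Under the hypothesis of Theorem \ref{main}, (\ref{palm}) and Proposition \ref{density} give $\E_N\sup|F|=o(\sqrt N)$. If $\rho_0$ is constant, then $\mu_t=\nu_t$, and the same bound follows from $\|K_{r_N}\|_2^2=o(1/N)$. In all cases, (\ref{linear}) gives $\E_N\sup|F|\leq C\sqrt{Ng_N}$.

The bracket of $M^R$ is $\int_0^tA_R^{\r_s}(\zeta(s))\,ds+O(C_R)$. The function $A_R^\r$ is a finite sum of terms $\varphi(\r)f(\zeta)$, with $\varphi$ smooth and $f$ local. Let $f_k$ be the average of $f$ over permutations of $[-k,k]^d\setminus\{0\}$. By Lemmas \ref{isdiv} and \ref{fb}(b), replacing $f$ by $f_k$ changes the time integral by $O(\sqrt N)$. By (\ref{le}) and the law of large numbers, $f_k(\zeta(s))-E_{Q_{\r_s}}f\to0$ in mean as $N\to\infty$ and then $k\to\infty$. Therefore, in probability,
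\begin{equation}\label{bracket}
\sup_{t\leq TN}\frac1N\Big|\langle M^R\rangle_t-\int_0^t\sigma_R^2(\r_s)\,ds\Big|\to0.
\end{equation}

{\it Step 3: conclusion.} Let $R=R_N\to\infty$ slowly. Then $\sup|\mathcal E^R|=o(\sqrt N)$ in probability, the jumps of $M^R$ are $o(\sqrt N)$, and (\ref{bracket}) holds with $\sigma^2$ in place of $\sigma_R^2$. With $\chi=\chi^{X(0)/N}$, equation (\ref{decomp}) becomes
\begin{multline*}
Z_N(t)=-m\sqrt N\int_0^t\big[\rho(s,\chi(s)+Z_N(s)/\sqrt N)-\rho(s,\chi(s))\big]ds\\+\frac{M^R_{Nt}-mF_{Nt}}{\sqrt N}+o(1).
\end{multline*}
By Gronwall's inequality, $\sup|Z_N|/\sqrt{g_N}$ is tight. So we may linearize the integrand, and we may replace $\r_{Ns}$ by $\rho(s,\chi(s))$ in (\ref{bracket}).

By Markov's inequality, all these errors also vanish in conditional probability, uniformly over sets of initial states whose probability tends to $1$. Take any sequence of such states with $X(0)/N\to u$. The martingale central limit theorem (Theorem 7.1.4 of \cite{EK}) gives
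$$N^{-1/2}M^R_{N\cdot}\Rightarrow\int_0^\cdot\sigma(\rho(s,\chi^u(s)))\,dB.$$
When $F=o(\sqrt N)$, continuity of the solution map of the linear equation gives $Z_N\Rightarrow Z^u$. When $n\perp m$, the terms containing $m$ drop out of $n\cdot Z_N$, and no condition on $F$ is needed. By compactness of the torus, both theorems follow. \qed

\section{Proof of Proposition \ref{corrector}}

We work on $\Z^d$ at a fixed density $\r$. Let $\W$ be the space of local forms whose divergence is $\L\theta$ for some local $\theta$. By Lemma \ref{isdiv}, it is enough to show that $\W$ is dense among the covariant forms of finite norm. Let $\xi$ be such a form, orthogonal to $\W$. We show that $\xi=0$.

The idea is that $\xi$ generates one martingale for each particle. The martingales of two distant particles are nearly orthogonal. Their difference, however, is $o(\sqrt t)$.\vskip .2cm

{\it Step 1: a potential.} Let $\gamma(\eta)$ be a finite path of moves starting from a marked state, and let $F(\eta)$ be a weight. Assume that both depend on finitely many coordinates. Send the flow $F(\eta)$ along $\gamma(\eta)$ for every $\eta$, and sum over translations. This defines a local form $\omega$. Its divergence is the weight of the paths starting at a state minus the weight of those ending there. Since moves preserve $P_\r$,
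$$\langle\xi,\omega\rangle_\r=2\r^{-1}E_{P_\r}[F\,\xi(\gamma)],$$
where $\xi(\gamma)$ is the sum of $\xi$ along the path. If $\gamma$ is closed, then $\dv\omega=0$ and so $\omega\in\W$. As $F$ is arbitrary, $\xi$ almost surely sums to zero along every closed path.

Suppose $\eta_x=\eta_{x'}=1$ and $\eta_h=0$. Then $(x,\eta)$ is joined to $(x',\eta)$ by a sequence of bonds which depends only on $x,x',h$ and has length polynomial in their distances. Indeed, we repeatedly bring the hole next to the mark by exchanges avoiding the mark, and let the mark jump. Once the mark is at $x'$, we restore $\eta$ by exchanges avoiding $x'$.

Let $\Delta(x,x',\eta)$ be the sum of $\xi$ along any such path. It is additive in $(x,x')$. Regarded as a function of states with two marks, it satisfies
\begin{equation}\label{grad}
\nabla_e\Delta=\xi_e(x',\eta)-\xi_e(x,\eta).
\end{equation}

Let $\pi(y)$ be the particle nearest to $y$ in the sup-norm, with ties broken lexicographically. Put $\delta_i=\Delta(\pi(0),\pi(\e_i),\eta)$. Fix the positions of $\pi(0)$, $\pi(\e_i)$ and the hole nearest to $0$, and let $n$ be their largest distance from $0$. On this event $\delta_i$ has $L^2$ norm at most $Cn^C\|\xi\|_\r$, and the event has probability at most $Ce^{-cn^d}$. By H\"older's inequality, $\delta_i\in L^q(P_\r)$ for every $q<2$. Hence
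\begin{equation}\label{growth}
\|\zeta_y\Delta(0,y,\zeta)\|_{L^q(Q_\r)}\leq C_q|y|\qquad(q<2).
\end{equation}

{\it Step 2: sublinearity.} We claim that $E_{P_\r}\delta_i=0$. Let $\mathcal G_y$ be the event that $y+[-R,R]^d$ contains both a particle and a hole. Apply the construction of Step 1 with the weight $1_{\mathcal G_0}1_{\mathcal G_{\e_i}}$ and a path from $(\pi(0),\eta)$ to $(\pi(\e_i),\eta)$. The resulting form $\omega$ has
$$\dv\omega(x,\eta)=\sum_{y:\,\pi(y)=x}1_{\mathcal G_y}\big(1_{\mathcal G_{y+\e_i}}-1_{\mathcal G_{y-\e_i}}\big).$$
This function has range $CR$ and $L^2$ norm at most $CR^Ce^{-cR^d}$. Being a divergence, it has mean zero under every $Q_{\r'}$. By Lemma \ref{isdiv} it equals $\dv\omega'$, where $\|\omega'\|_\r\to0$ as $R\to\infty$. Since $\omega-\omega'\in\W$, we get $\langle\xi,\omega\rangle_\r\to0$, which proves the claim.

Now apply the ergodic theorem along each coordinate axis to obtain
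\begin{equation}\label{sub}
\|\zeta_y\Delta(0,y,\zeta)\|_{L^1(Q_\r)}=o(|y|).
\end{equation}

{\it Step 3: harmonicity.} Seen from the first mark, a state with two marks is a pair $(y,\zeta)$ with $y\neq0$ and $\zeta_y=1$. Let $\L_2$ and $P_t$ be the generator and semigroup of this process. The measure $\m=\sum_{y\neq0}\delta_y\otimes\zeta_yQ_\r(d\zeta)$ is invariant. The adjoint semigroup $P_t^*$ is that of the process with rates $p(-\cdot)$.

Let $g(y,\zeta)$ be local, with finite support in $y$. Take a large cube $\Lambda$ which supports $\L_2g$. This function vanishes when $\Lambda$ is full, and its $\m$-integral is zero at every density. So it sums to zero over the states in $\Lambda$ with any given number of particles. If $\Lambda$ is not full, any two such states are joined by moves which leave the first mark alone, as in Step 1. Hence $\L_2g=\dv\Omega$ for a local form $\Omega$ on states with two marks.

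Summing $\Omega$ over the position of one mark gives a local form $\Omega^{(k)}$ for the remaining mark, $k=1,2$. Define $g^{(k)}$ from $g$ in the same way. Moves permute the particles, so $\dv\Omega^{(k)}=\L g^{(k)}$, that is, $\Omega^{(k)}\in\W$. By (\ref{grad}) and translation invariance,
$$\int\Delta\,\L_2g\,d\m=-\tfrac12\big(\langle\xi,\Omega^{(2)}\rangle_\r-\langle\xi,\Omega^{(1)}\rangle_\r\big)=0.$$

By the graphical construction, $P_tg$ decays faster than any exponential in $|y|$, and so does its dependence on a distant coordinate. It can therefore be approximated by local functions, together with $\L_2P_tg$, in the norm $\sup(1+|y|)^{d+2}|\cdot|$. In view of (\ref{growth}), the last identity extends to $P_tg$. Thus $\int\Delta\,P_tg\,d\m$ does not depend on $t$, and $P_t^*\Delta=\Delta$.\vskip .2cm

{\it Step 4: two particles.} Fix a large $t$. Run the adjoint process from $\m$ conditioned on $|y|\leq\sqrt t$. Call the marks $X$ and $X'$, and let $Y=X'-X$. At all times, the law of the process has density at most $Ct^{-d/2}$ with respect to $\m$. The law of the environment seen from either mark has density at most $1/\r$ with respect to $Q_\r$. This density tends to $1$ in $L^1$ as $t\to\infty$.

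By Step 3, $M_s=\Delta(X_s,X'_s,\eta(s))$ is a martingale. Its quadratic variation is
\begin{equation}\label{qv}
[M]_t=\sum_{\text{jumps }e\text{ up to time }t}\big(\xi_e(X',\eta)-\xi_e(X,\eta)\big)^2.
\end{equation}
To see this, approximate $\Delta$ by local functions $f_n$ in $L^{3/2}(e^{-|y|}\m)$. The operators $P_s^*$, $s\leq t$, are uniformly bounded on this space, and the law of the process is at most $C_te^{-|y|}\m$. The pure jump martingales obtained from $P^*_{t-s}f_n$ converge to $M$ in $L^{3/2}$. So their quadratic variations converge, by the Burkholder--Davis--Gundy inequality. Their jumps $\nabla_eP^*_{t-s}f_n$ converge in measure to $\nabla_e\Delta$. This gives (\ref{qv}), and so $E(M_t-M_0)^2\leq Ct\|\xi\|_\r^2$.

In equilibrium the variance of a tagged particle at time $t$ is at most $Ct$. This is Theorem 1.2 of \cite{S} when $d=2$; for $d\geq3$ see \cite{SVY}. Hence $E|Y_t|^2\leq Ct$, and for $\epsilon,K>0$,
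$$P\big(|M_t|>\epsilon\sqrt t\big)\leq\frac C{K^2}+\frac C{\epsilon\,t^{(d+1)/2}}\sum_{|y|\leq K\sqrt t}\|\zeta_y\Delta(0,y,\zeta)\|_{L^1(Q_\r)}.$$
By (\ref{sub}), $M_t/\sqrt t\to0$ in probability, and likewise $M_0/\sqrt t\to0$. Together with the $L^2$ bound, this gives $(M_t-M_0)/\sqrt t\to0$ in $L^{3/2}$. By the Burkholder--Davis--Gundy inequality, $[M]_t/t\to0$ in probability.

Keep in (\ref{qv}) only the jumps within a fixed distance $R$ of $X$. The sum of $\xi_e(X',\eta)^2$ over these jumps has mean $o(t)$. Indeed, the bonds farther than $R'$ from $X'$ contribute at most $Ct$ times a tail of the series for $\|\xi\|_\r^2$. The other bonds contribute only when $|Y_s|\leq C(R+R')$, an event of probability $O(t^{-d/2})$.

So the sum of $\xi_e(X,\eta)^2$ over these jumps is $o(t)$ in probability. The same is then true for the stationary process started from $Q_\r$. By the ergodic theorem this sum, divided by $t$, converges in $L^1$. Its mean is $\sum\s_eE_{Q_\r}\xi_e^2$, summed over the bonds within distance $R$ of $0$. This must vanish for every $R$, and so $\xi=0$. \qed

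\section{Proof of Proposition \ref{transport}}

Let $\Lambda_r$ be the cylinder $\{|y_\parallel|\leq C\ell_r,\ |y_\perp|\leq Cr\}$, with a constant which may be enlarged finitely many times. In this section, flows are on nearest-neighbor edges and $\dv\phi$ is the usual lattice divergence.\vskip .2cm

{\it Step 1: the corrector.} Since $\partial_r\beta_r=-\nabla\cdot(y_\perp\beta_r/r)$, we have $k_r-k_{2r}=m\cdot\nabla g+\nabla\cdot U$, where
$$g=\frac{\beta_r(y_\perp)}{|m|}\int_{-\infty}^{y_\parallel}(\alpha_{\ell_r}-\alpha_{\ell_{2r}}),\qquad U=\alpha_{\ell_{2r}}(y_\parallel)\int_r^{2r}\frac{y_\perp}{r'}\beta_{r'}(y_\perp)\,dr'.$$
Both are supported in $\Lambda_r$, and $g$ is odd. Also
$$|g|\leq Cr^{1-d},\quad|\nabla g|\leq Cr^{-d},\quad|m\cdot\nabla g|\leq C/V_r,\quad|U|\leq Cr/V_r.$$
Let $G=g^\square$, $\psi=(m\cdot\nabla g)^\square$, and $\Theta_r=\sum_yG(y)\zeta_y$. Then
\begin{equation}\label{G}
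\|G\|_2^2\leq Cr^{1/2},\quad\|G(\cdot+z)-G\|_2^2\leq C|z|^2r^{-3/2},\quad\|\psi\|_2^2\leq Cr^{-5/2}.
\end{equation}

Put $\psi_\pm(y)=\sum_zp(z)(G(y\pm z)-G(y))$. We use the identity
$$g(y+z)-g(y)-z\cdot\nabla g(y)=\nabla\cdot\Big(z\int_0^1(g(y+sz)-g(y))\,ds\Big).$$
Integrating it, and the formula for $k_r-k_{2r}$, over unit cubes gives flows in $\Lambda_r$ such that
\begin{equation}\label{flows}
\begin{aligned}
\psi_\pm&=\pm\psi+\dv\phi_\pm,&\|\phi_\pm\|_2^2&\leq Cr^{-3/2},\\
K_r-K_{2r}&=\psi+\dv\phi_0,&\|\phi_0\|_2^2&\leq Cr^{-1/2}.
\end{aligned}
\end{equation}

{\it Step 2: the identity.} We have
\begin{multline*}
\L\Theta_r=\sum_zp(z)\sum_{y\neq0,-z}\zeta_y(1-\zeta_{y+z})(G(y+z)-G(y))\\+\sum_zp(z)(1-\zeta_z)\sum_{y\neq0,z}\zeta_y(G(y-z)-G(y)).
\end{multline*}
In the variables $\hat\zeta_y=\zeta_y-\r$, expand
$$\L\Theta_r+\r(\zeta^{(r)}-\zeta^{(2r)})=q_0+\sum_{y\neq0}q_1(y)\hat\zeta_y+\sum_{(y,y')\in\mathcal P}q_2(y,y')\hat\zeta_y\hat\zeta_{y'}.$$
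Here $\mathcal P$ is the set of pairs of distinct nonzero sites. The left side has mean zero under every $Q_{\r'}$, so $q_0=\sum q_1=\sum q_2=0$. Explicitly,
\begin{align*}
q_1&\approx(1-\r)\psi_++\psi_-+\r(K_r-K_{2r}),\\
q_2&\approx-\sum_{y,z}p(z)\big[(G(y+z)-G(y))\delta_{(y,y+z)}+(G(y-z)-G(y))\delta_{(y,z)}\big].
\end{align*}
The sign $\approx$ means equality up to a function of size $O(r^{-d})$ supported within a bounded distance of the origin. Such a correction has sum zero, since both sides do. It is therefore the divergence of a flow of energy $O(r^{-2d})$.

In $q_1$ the terms in $\psi$ cancel. By (\ref{flows}), $q_1$ is the divergence of a flow in $\Lambda_r$ of energy at most $Cr^{-1/2}$.

We claim that $q_2$ is the divergence of a flow in $\Lambda_r\times\Lambda_r\subset\Z^{2d}$ of energy at most $Cr^{-3/2}$. First move the charges from $(y,y+z)$ to $(y,y)$, and from $(y,z)$ to $(y,0)$. Then use $\phi_+$ along the diagonal and $\phi_-$ along $\Z^d\times\{0\}$. By (\ref{G}) and (\ref{flows}) these flows have the stated energy. They leave the charge $\sum_y\psi(y)(\delta_{(y,0)}-\delta_{(y,y)})$.

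There is a unit flow in $\Lambda_r$ from $y$ to $0$ of energy at most $Cr$. To build it, spread the mass over a ball of radius $r$, translate the ball, and collect the mass again. Spreading and collecting use paths of length $Cr$, so they cost $Cr$. The translation costs $C\ell_rr^{1-d}\leq Cr$. Using this flow in the second variable, for each $y$, removes the remaining charge at cost $Cr\|\psi\|_2^2\leq Cr^{-3/2}$. This proves the claim.

Map $\Z^{2d}$ into $\mathcal P$ by a map of bounded displacement which fixes $\mathcal P$. Replace each edge by a bounded path in $\mathcal P$ which moves one point at a time across a bond. A step from $(y,b)$ to $(y,b')$ corresponds to the function $\hat\zeta_y(\zeta_b-\zeta_{b'})$. Treat $q_1$ in the same way in $\Z^d\setminus\{0\}$. We obtain the identity in (\ref{tid}) with
\begin{equation}\label{omega}
(\omega_r^\r)_e=(\zeta_b-\zeta_{b'})\Big(k_e^\r+\sum_{y\notin e}k_e(y)\hat\zeta_y\Big).
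\end{equation}
All sites here lie in $\Lambda_r\setminus\{0\}$, the $k_e(y)$ do not depend on $\r$, and
$$\sum_e\sup_\r(k_e^\r)^2\leq Cr^{-1/2},\qquad\sum_{e,y}k_e(y)^2\leq Cr^{-3/2}.$$
A jump of the mark by $z$ changes $\Theta_r$ by $\sum_{y\neq0,z}(G(y-z)-G(y))\hat\zeta_y+O(r^{-d})$. The norm bounds in (\ref{tid}) now follow from (\ref{G}).\vskip .2cm

{\it Step 3: the estimate.} Let $r\leq r_N$. The choice of $r_N$ gives $V_rh_N\leq Cr^{1/8}$, and
$$V_r\ell_r^2/N^2=r^{1/2}(V_r/N)^2\leq Cr^{3/4}.$$
On $x+\Lambda_r$ the profile differs from $\rho_x$ by at most $C\ell_r/N$. So (\ref{palm}) and (\ref{linear}) show that, for $k$ supported in $\Lambda_r$,
\begin{equation}\label{frozen}
\E_N\Big(\sum_yk(y)(\zeta_y(s)-\r_s)\Big)^2\leq Cr^{3/4}\|k\|_2^2.
\end{equation}

Use (\ref{omega}) with $\r=\r_s$. This is still a form, because its bonds avoid the mark. By (\ref{frozen}) its expected energy is at most $Cr^{-1/2}$. By Lemma \ref{fb}(b), the supremum of $|\int_0^t\dv\omega_r^{\r_s}ds|$ has mean at most $Cr^{-3/16}\sqrt N$. By (\ref{G}) and (\ref{frozen}), the Dynkin martingale of $\Theta_r$ satisfies the same bound. Put $f(s)=\r_s(\zeta^{(r)}(s)-\zeta^{(2r)}(s))$. Then
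$$\int_0^tf\,ds=\Theta_r(0)-\Theta_r(t)+\mathcal R_t,\qquad\E_N\sup_t|\mathcal R_t|\leq Cr^{-3/16}\sqrt N.$$

It remains to bound $\Theta_r$. As $\sum G=0$, (\ref{frozen}) gives $\E_N\Theta_r^2\leq Cr^{5/4}$ and $\E_Nf^2\leq Cr^{-7/4}$. Compare $\Theta_r(t)$ with its average over a time interval of length $\tau=r^{3/2}$ containing $t$. This gives
$$\sup_t|\Theta_r(t)|\leq2\sup_t|\mathcal R_t|+\tau^{1/2}\|f\|_{L^2(0,TN)}+\tau^{-1/2}\|\Theta_r\|_{L^2(0,TN)}.$$
The right side has mean at most $Cr^{-1/8}\sqrt N$, and (\ref{tbound}) follows. \qed

\section{Proof of Proposition \ref{density}}

Let $n_1,\dots,n_{d-1}$ be an orthonormal basis of $m^\perp$. Write $\partial_i=n_i\cdot\nabla$, and $\partial_\parallel$ for the derivative along $m$. Put
$$\Sigma=\sum_zp(z)\,z\otimes z,\qquad J_i=-\sum_z\a(z)(n_i\cdot z)\,\eta_0\eta_z.$$
Each transversal current $J_i$ has mean zero under every $P_\r$. In $d=2$ our hypothesis says that $J_1=0$. In $d\geq3$ we first decompose these currents.

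\subsection{The Transversal Current}
For local $f,g$ put $\la f,g\ra=\sum_y\operatorname{Cov}_{P_\r}(f,g\circ\tau_y)$. Let $\|g\|_1^2=\la g,-Lg\ra$ and $\|f\|_{-1}=\sup\{\la f,g\ra:\|g\|_1\leq1\}$. We use the fluctuation-dissipation theorem in the following form (\cite{LY}, \cite{LOV}; see also chapter 7 of \cite{KLO}).
\begin{quote}
If $d\geq3$ and $J$ is local with $E_{P_\r}J=0$ and $\la J,\eta_0\ra=0$, then the infimum of $\|J-L\theta\|_{-1}$ over local $\theta$ is zero.
\end{quote}
For a form $\omega$ on configurations with finitely many nonzero components, all local, let $\bar\omega$ be the sum of its translates.

\begin{lemma}\label{current}
Let $d\geq3$ and let $\epsilon>0$ be small. There are a finite smooth partition of unity $\{\varphi_j\}$ on $I$, local functions $\theta_{ij}$, finitely supported $\gamma_{ij}$ with sum zero, and forms $\omega_{ij}$ as above, such that
$$J_i=L\theta_{ij}+\sum_y\gamma_{ij}(y)\eta_y+\dv\omega_{ij},$$
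and $E_{P_\r}(\bar\omega_{ij})_e^2\leq\epsilon^2$ for all $e$ and all $\r\in\operatorname{supp}\varphi_j$. The eigenvalues of the symmetric part $\mathsf D^j$ of the matrix
$$\Big(\tfrac12n_i\cdot\Sigma n_{i'}-\sum_y(n_{i'}\cdot y)\gamma_{ij}(y)\Big)_{i,i'}$$
lie in an interval $[c,C]$ which does not depend on $\epsilon$.
\end{lemma}

{\it Proof.} By continuity and compactness it suffices to treat one $\r$, and we drop the index $j$. Choose $\theta_i$ so that $f_i=J_i-L\theta_i$ has small $\|\cdot\|_{-1}$ norm. Expand $f_i=\sum_A\mathfrak f(A)\Psi_A$ in the orthonormal basis $\Psi_A=\prod_{y\in A}(\eta_y-\r)/\sqrt{\r(1-\r)}$. Since $f_i$ has mean zero at every density, $\sum_{|A|=k}\mathfrak f(A)=0$ for each $k$. The part of degree one defines $\gamma_i$.

For $k\geq2$, consider the graph of $k$-point sets in which $A$ is adjacent to the sets obtained by moving one point across a bond. A finitely supported flow $\phi$ with divergence $\mathfrak f$ represents the degree $k$ part $f^{(k)}$ of $f_i$ as $\dv\omega$. The norm of $\bar\omega$ is a constant times the $\ell^2$ norm, over translation classes, of the sum $\bar\phi$ of the translates of $\phi$. By Hilbert space duality, the infimum of $\|\bar\phi\|$ is the supremum of $\sum\mathfrak f\,U$ over functions $U$ whose gradient is translation invariant and has norm at most $1$.

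For such $U$, the difference $U(A+y)-U(A)$ does not depend on $A$. It tends to zero as the points of $A$ are spread apart. So $U$ is translation invariant. With the points labeled, the quotient graph is roughly isometric to $\Z^{d(k-1)}$. It therefore has no nonconstant harmonic functions of finite energy \cite{Soardi}. Hence $U$ is a limit in energy of functions with finite support modulo translations, and the supremum is at most $C\|f^{(k)}\|_{-1}$. Different degrees are orthogonal, so the bound on $\bar\omega_i$ follows.

We turn to the matrix. Formally, $L^*\sum_y(n_{i'}\cdot y)\eta_y=-\sum_yJ_{i'}\circ\tau_y$, and this identity is exact when paired with a local function. Also $\sum_y(n_{i'}\cdot y)\operatorname{Cov}(J_i,\eta_y)=0$, because $\a$ is odd. Therefore
$$-\r(1-\r)\sum_y(n_{i'}\cdot y)\gamma_i(y)=-\la\theta_i,J_{i'}\ra.$$
For any linear combination of the indices,
$$-\la\theta,J\ra=\|\theta\|_1^2-\la\theta,f\ra\geq-\|f\|_{-1}^2/4.$$
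As $\Sigma$ is positive definite, this gives the lower bound. The same equality gives $\|\theta\|_1\leq\|J\|_{-1}+\|f\|_{-1}$. Finally $\|J\|_{-1}\leq C$, since $J$ is a fixed finite sum of terms $\nabla_eF$ with $F$ local. This gives the upper bound. \qed

Put $\mathsf D(\r)=\sum_j\varphi_j(\r)\mathsf D^j$ in $d\geq3$, and $\mathsf D(\r)=\frac12n_1\cdot\Sigma n_1$ in $d=2$.

\subsection{The Dual Equation}
Write $r=r_N$, $\ell=\ell_r$, $V=V_r$, and fix $\epsilon$. Below, constants may depend on $\epsilon$ unless we say otherwise. The kernel $K_r$ is an average of translates of $k_r$ over the unit cube. So it suffices to treat $k_r(\cdot-x)$, with $x$ ranging over a translate of the lattice. We call a random variable depending on $(t,x)$ \emph{negligible} if its expected absolute value, averaged over $x$ and $t\leq TN$, is $o(N^{-1/2})$.\vskip .2cm

{\it Step 1: the test function.} For $s\leq t$, let $\Phi_s(y)=y+(t-s)(1-2\rho_y(s))m$. This is the position at time $t$ of the characteristic through $(s,y)$. Since $T<T_*$, the map $\Phi_s$ is uniformly bi-Lipschitz, and $|\nabla^k\Phi_s|\leq C_kN^{1-k}$. Let $x_s=\Phi_s^{-1}(x)$. The density along this characteristic is a constant $\r_*=\rho_x(t)$.

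Let $\beta(s,\cdot)$ solve $\partial_s\beta+\mathsf D(\r_*):\nabla^2\beta=0$ on $m^\perp$, with $\beta(t,\cdot)=\beta_r$. Define
$$\psi(s,y)=\alpha_\ell\big((\Phi_s(y)-x)_\parallel\big)\,\beta\big(s,(y-x)_\perp\big),\qquad Y_s=\sum_{y\in\Z^d}\psi(s,y)\bar\eta_y(s),$$
with $\eta$ extended periodically. We must show that $Y_t$ is negligible.

Put $w=w_s=(r^2+t-s)^{1/2}$, so that $w\leq C\sqrt N\ll\ell$. Define the envelope
$$\Gamma(s,y)=\ell^{-1}w^{1-d}\exp\big(-|(y-x_s)_\parallel|/\ell-|(y-x_s)_\perp|/w\big).$$
We have $\sum_y\Gamma\leq C$ and $\Gamma\leq C/V$. After periodization, also $\sum_x\Gamma\leq C$. Gaussian bounds give
$$|\nabla^k\psi|\leq Cw^{-k}\Gamma,\qquad|\nabla^k\partial_\parallel\psi|\leq C\ell^{-1}w^{-k}\Gamma,\qquad|y-x_s|\,|\nabla^2\psi|\leq C\ell w^{-2}\Gamma.$$
The constant in the bound on $\nabla\psi$ does not depend on $\epsilon$.

Three kinds of terms are negligible.

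(i) Let $F$ be local and $|k|\leq C\epsilon_s\Gamma$. By Lemma \ref{HW}, the average over $x$ of $E|\sum_yk[F]_y|$ is at most $C\epsilon_s\sqrt{h_N}$. So $\int_0^t\sum_yk[F]_y\,ds$ is negligible if $\int_0^t\epsilon_s\,ds\leq N^{-c}$. By (\ref{scales}) this holds for
$$\epsilon_s=w^{-3}+(\ell w)^{-1}+\ell N^{-1}w^{-2}.$$

(ii) Let $f(s,y)$ be deterministic with $|f|\leq C/N$ and $|\nabla f|\leq C/N^2$. Comparing the sum with an integral and integrating by parts, we get $|\sum_y\partial_i\psi\,f|\leq C/(Nw^2)$. Its time integral is $O(N^{-1}\log N)$.

(iii) A martingale whose jump across $e$ is at most $C\Gamma(s,b)/w$ has variance at most $C\int_0^t\ell^{-1}w^{-d-1}ds\leq C/V=o(1/N)$.

The variable $Y_0$ has variance at most $C/V$, and the Dynkin martingale of $Y$ is of kind (iii). It remains to study $\int_0^t(\partial_s+L)Y_s\,ds$.\vskip .2cm

{\it Step 2: expansion.} By (\ref{burgers}), $\partial_s\rho_y=E_{\nu_s}L\eta_y+O(N^{-2})$. Hence
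\begin{multline*}
(\partial_s+L)Y=\sum_y\Big(\partial_s\psi(y)+\sum_zp(z)(\psi(y+z)-\psi(y))\Big)\bar\eta_y\\-\sum_{y,z}\a(z)(\psi(y+z)-\psi(y))[\eta_0\eta_z]_y+O(N^{-2}).
\end{multline*}
Expand $\psi$ to second order. The remainders are of kind (i). So is the second-order term in the last sum, because it changes sign, up to third order, under $(y,z)\mapsto(y+z,-z)$. We also have
$$[\eta_0\eta_z]_y=\rho_{y+z}\bar\eta_y+\rho_y\bar\eta_{y+z}+\bar\eta_y\bar\eta_{y+z},\qquad\sum_z\a(z)z_\parallel=|m|.$$
Up to terms of kind (i), we obtain
\begin{multline}\label{expand}
(\partial_s+L)Y=\sum_y\big(\partial_s\psi+(1-2\rho_y)m\cdot\nabla\psi+\tfrac12\Sigma:\nabla^2\psi\big)\bar\eta_y\\-\sum_{y,z}\a(z)z_\parallel\,\partial_\parallel\psi(y)\,\bar\eta_y\bar\eta_{y+z}+\sum_{i,y}\partial_i\psi(y)[J_i]_y.
\end{multline}

For the middle sum, apply Lemma \ref{quad} at scale $w_s$ to the family of envelopes indexed by $x$. The coefficients are at most $C\Gamma/\ell$. On average the remainders contribute at most
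$$C\ell^{-1}\int_0^t(w^{-d}+h_N)\,ds\leq C\ell^{-1}\log N.$$
To the divergences apply Lemma \ref{fb}(a). Its first term is on average at most $C(g_NN/\ell^2V)^{1/2}$. By Schwarz inequality with the weight $\Gamma$, and Proposition \ref{entropy}, its second term is on average at most $Cg_N/\ell$. All three bounds are $o(N^{-1/2})$ by (\ref{scales}).\vskip .2cm

{\it Step 3: the last sum in (\ref{expand}).} This sum is absent in $d=2$, so let $d\geq3$ and $h_N=1/N$. Removing the centering of $J_i$ produces a term of kind (ii). Insert Lemma \ref{current} with the weights $k_{ij}(s,y)=\partial_i\psi(s,y)\varphi_j(\rho_y(s))$. There are three contributions.

For the terms $L\theta_{ij}$, apply Dynkin's formula to $\sum_yk_{ij}[\theta_{ij}]_y$. The boundary terms are on average at most $C\sqrt{h_N}/r$. The martingale is of kind (iii). The time derivative of $k_{ij}$ gives a term of kind (i), and that of the centering gives a term of kind (ii).

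In the terms with $\gamma_{ij}$, replace $\eta$ by $\bar\eta$, at the cost of a term of kind (ii). Then sum by parts. Up to terms of kind (i), the effect is to replace $\frac12\Sigma:\nabla^2\psi$ in (\ref{expand}) by $\sum_{i,i'}\mathsf D_{ii'}(\rho_y)\partial_i\partial_{i'}\psi$.

The terms with $\omega_{ij}$ add up to $\dv\Omega$, where $\Omega_e=\sum_{i,j}k_{ij}(s,b)(\bar\omega_{ij})_e+O(\Gamma w^{-2})$. Thus
$$(E\Omega_e^2)^{1/2}\leq C_0\,w^{-1}\Gamma(s,b)\,\varepsilon_e(s),\qquad\varepsilon_e=\sum_{i,j}\varphi_j(\rho_b)\big(E(\bar\omega_{ij})_e^2\big)^{1/2}+C/r.$$
Here and below $C_0$ does not depend on $\epsilon$. By (\ref{le}), $N^{-d}\sum_e\varepsilon_e(s)^2\leq C_0\epsilon^2+o(1)$ uniformly in $s$.

Apply Lemma \ref{fb}(a). Its first term is at most $CV^{-1/2}$. Average its second term over $x$ and $t$, using $\sum_x\Gamma\leq C_0$ and $N^{-1}\int_s^{TN}w^{-1}dt\leq C_0N^{-1/2}$. By Schwarz inequality and Proposition \ref{entropy}, the result is at most
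$$\frac{C_0}{\sqrt N}\int_0^{TN}N^{-d}\sum_e\varepsilon_e\D_e^{1/2}\,ds\leq\frac{C_0\epsilon+o(1)}{\sqrt N}.$$

{\it Step 4: conclusion.} In every dimension, up to terms of kind (i), what remains of (\ref{expand}) is
$$\sum_y\Big(\partial_s\psi+(1-2\rho_y)m\cdot\nabla\psi+\sum_{i,i'}\mathsf D_{ii'}(\rho_y)\partial_i\partial_{i'}\psi\Big)\bar\eta_y.$$
The factor $\alpha_\ell((\Phi_s(y)-x)_\parallel)$ is constant along characteristics, and $\beta$ solves its heat equation. Also $|\rho_y-\r_*|\leq C|y-x_s|/N$. So the coefficient of $\bar\eta_y$ is at most $C((\ell w)^{-1}+\ell N^{-1}w^{-2})\Gamma$, and this term too is of kind (i).

We have shown that the average of $E|Y_t|$ is at most $(C_0\epsilon+o(1))N^{-1/2}$. The variable $Y_t=\sum_yk_r(y-x)\bar\eta_y(t)$ does not depend on $\epsilon$, which is arbitrary. The proposition follows. \qed

\end{document}
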